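\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\rd{\operatorname{rd}}
\newcommand\disc{\operatorname{disc}}
\newcommand\Res{\operatorname{Res}}
\newenvironment{stmt}[1]{\par\medskip\noindent\textsc{#1}.\ \itshape}{\par\medskip}

\begin{document}

\centerline{\LARGE Small discriminants and division polynomials}

\vskip 1.5cm

We study the smallest nonzero discriminant of a monic polynomial of degree $n$
with integer coefficients. The classical constructions give $n^{(1-o(1))n}$ for
irreducible polynomials and $(Cn)^{n/2}$ for reducible ones. We show that
neither exponent is the true one.

The first section states the problem and recalls these constructions, due to
Scholz and to Simon.

We then replace cyclotomic polynomials by the division polynomials of a point
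on a family of elliptic curves (section~2). An analytic argument shows that, at
a root, the derivative of such a polynomial is on average no larger than a
constant times the square root of the degree (section~3).

In section 4 we deduce, in every degree $n$, a monic polynomial with Galois
group $S_n$ whose discriminant is at most $(Cn)^{n/2}$ in absolute value.

Section 5 drops irreducibility and reaches $(Cn)^{n/3}$, again in every degree.
It ends with an obstacle to going below the exponent $\frac12$ in the
irreducible case.
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Statement of the problem and first bounds}

The root discriminant of a monic polynomial $f$ of degree $n$ is
$$
\rd(f)=|\disc f|^{1/n}=\prod_{f(\alpha)=0}|f'(\alpha)|^{1/n}.
$$
Consider the following conditions on a monic $f\in\Z[u]$ of degree $n$:
\begin{description}
\item[1)] $f$ has no multiple root;
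\item[2)] $f$ is irreducible over $\Q$;
\item[3)] $f$ is irreducible, with Galois group $S_n$.
\end{description}
Let $a_n\le b_n\le c_n$ be the minima of $\rd(f)$ under 1), 2), 3)
respectively.

\medskip
\noindent\textbf{Problem:} How small are $a_n$, $b_n$, $c_n$ for large $n$? In
particular, can $b_n$ or $c_n$ be smaller than $n$ by a power of $n$, and can
$a_n$ be of smaller order than $\sqrt n$?
\medskip

The study of these minima goes back at least to Scholz \cite{scholz}; see
Simon \cite{simon} and the survey talk of Roberts \cite{roberts}. The trinomial
$u^n-u-1$ has Galois group $S_n$ \cite{osada}, and its discriminant has
absolute value $n^n+(-1)^n(n-1)^{n-1}$. Thus
$$
c_n\le(1+o(1))\,n. \leqno(1.1)
$$
Scholz used the cyclotomic polynomial $\Phi_m$, with $m$ the product of the
first primes, which gives
$$
b_n=O\Big(\frac{n\log\log n}{\log n}\Big)\quad\text{for infinitely many }n.
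\leqno(1.2)
$$
Simon observed that the products $\Phi_1\Phi_2\cdots\Phi_m$ do much better:
$$
a_n=O(\sqrt n)\quad\text{for infinitely many }n. \leqno(1.3)
$$
We know of no earlier improvement of the exponents in (1.1)--(1.3). In the
other direction, the bounds for field discriminants give
$\liminf b_n\ge4\pi e^\gamma=22.38\ldots$ \cite{odlyzko}. Class field towers
contain fields of large degree and bounded root discriminant, but they give no
control of the index of $\Z[\alpha]$ in the ring of integers, and so no upper
bound for $b_n$.

In the three examples the roots lie on or near a circle, about $1/n$ apart. The
roots of our polynomials will spread over a region of the plane, where there is
room for a spacing $1/\sqrt n$. This picture is only a guide and is not used in
the proofs.

Implied constants are absolute. We write $h$ for the absolute logarithmic Weil
height. If $a$ and $b\ne0$ are algebraic integers, $h(a/b)$ is at most the mean
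of $\log\max(|a|,|b|)$ over the complex embeddings, with equality when $a$ and
$b$ are coprime.

\section{A family of elliptic curves}

Consider the curve and the point
$$
E_t:\ y^2+y=x^3+tx,\qquad P=(0,0).
$$
The discriminant is $\Delta(t)=-64t^3-27$. Its zeros are not algebraic
integers, so $E_t$ is smooth whenever $t$ is one. Over any field, $P$ is a
nonsingular point of $E_t$.

Let $W_m(t)\in\Z[t]$ be the value at $P$ of the $m$-th division polynomial
(\cite{aec}, Exercise~3.7). The $W_m$ form an elliptic divisibility sequence in
the sense of Ward \cite{ward}:
$$
W_0=0,\quad W_1=W_2=1,\quad W_3=-t^2,\quad W_4=-2t^3-1,\quad W_5=t^6-2t^3-1,
$$
$$
\begin{array}{l}
W_{2m+1}=W_{m+2}W_m^3-W_{m-1}W_{m+1}^3,\\[1mm]
W_2W_{2m}=W_m(W_{m+2}W_{m-1}^2-W_{m-2}W_{m+1}^2),
\end{array} \leqno(2.1)
$$
$$
W_{m+2}W_{m-2}=W_{m+1}W_{m-1}+t^2W_m^2. \leqno(2.2)
$$
If $E_t$ is smooth, in any characteristic, then $W_m(t)=0$ exactly when $mP=O$.
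Otherwise
$$
x(mP)=-W_{m-1}W_{m+1}/W_m^2. \leqno(2.3)
$$
Our final polynomials will be in the variable $u=t^3$.

\begin{stmt}{Lemma 1}
\textup{(a)} $\deg W_m\le(m^2-1)/4$ for $m\ge1$. If $m$ is odd there is
equality, and the leading coefficient is $\pm1$.

\textup{(b)} If $3\mid m$, then $W_m\in t^2\Z[t^3]$. If $3\nmid m$, then
$W_m=w_m(t^3)$, where $w_m\in\Z[u]$ and $w_m(0)=\pm1$.

\textup{(c)} $W_m$ and $W_{m+1}$ have no common zero in any field.
\end{stmt}

\textit{Proof.} On the curve $y^2+sy=x^3+tx$, the value at $P$ of the $m$-th
division polynomial lies in $\Z[s,t]$. It is homogeneous of degree $m^2-1$ if
$s$ and $t$ are given degrees $3$ and $4$. So $t^j$ can occur in $W_m$ only if
$4j\le m^2-1$ and $j\equiv m^2-1 \pmod 3$.

The two extreme coefficients are the values at $(s,t)=(0,1)$ and
$(s,t)=(1,0)$. On these two curves $P$ has order $2$ and $3$ respectively, and
the first four values are $1,0,-1,0$ and $1,1,0,-1$. In each case, for an index
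prime to the order of $P$, exactly one of the two terms on the right of (2.1)
is nonzero. By induction the value is $\pm1$. This proves (a) and (b).

For (c), fix $t$ in a field and let $m$ be minimal with
$W_m(t)=W_{m+1}(t)=0$. Then $m\ge3$ and $W_{m-1}(t)\ne0$. Relation (2.2) at the
index $m-1$ gives $t=0$, which contradicts (b).

\medskip

The family was chosen for its behaviour modulo $3$.

\begin{stmt}{Lemma 2}
\textup{(a)} If $M$ is a power of $3$, then
$W_M\equiv\pm t^{(M^2-1)/4}\pmod 3$.

\textup{(b)} If $m$ is prime to $6$, then $\pm w_m$ is monic of degree
$(m^2-1)/12$ and separable modulo $3$. For distinct primes $p,p'>3$, the
polynomials $w_p$ and $w_{p'}$ are coprime modulo $3$.
\end{stmt}

\textit{Proof.} Let $t\in\overline{\F}_3^{\,*}$. Choose $\kappa$ and $X_0$ with
$\kappa^4=t$ and $X_0^3+X_0=\kappa^{-6}$. The substitution
$x=\kappa^2(X-X_0)$, $y=1+\kappa^3Y$ turns $E_t$ into the fixed elliptic curve
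$$
Y^2=X^3+X,
$$
and $P$ into $(X_0,Y_0)$, where $Y_0=-\kappa^{-3}$. Hence $u=t^3=Y_0^{-4}$.
Every point $(X_0,Y_0)$ of this curve with $Y_0\ne0$ arises in this way.

The fixed curve has no point of order $3$, its third division polynomial being
$-1$. So $W_M$ has no nonzero root modulo $3$, and (a) follows from Lemma~1(a).

Let $m$ be prime to $6$. The degree and leading coefficient of $w_m$ are given
by Lemma~1. The $m^2-1$ nonzero points killed by $m$ have $Y\neq0$, and $Y^4$
takes each value at no more than $12$ points. So $w_m$ has at least
$(m^2-1)/12$ distinct roots in $\overline{\F}_3$, and it is separable. Finally
a root of $w_p$ is nonzero, and $P$ has order $p$ there, so it is not a root of
$w_{p'}$.

\section{An analytic argument}

Let $\Sigma\subset\C$ be the set of the three zeros of $\Delta$. For
$t\notin\Sigma$ put
$$
\rho(t)=\min(1,\operatorname{dist}(t,\Sigma)),\qquad
L(t)=\log\frac{3+|t|}{\rho(t)}\ \ge1.
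$$
The function $L$ will measure all error terms. Note that
$\log(1/\rho)=\log^+|1/\Delta|+O(1)$.

Let $\lambda_t$ be the N\'eron local height on $E_t(\C)\setminus\{O\}$,
normalized as in \cite{ataec}, Chapter~VI, so that it does not depend on the
Weierstrass equation. Put
$$
\Lambda_t=\lambda_t+\tfrac1{12}\log|\Delta(t)|,\qquad g(t)=12\,\Lambda_t(P).
$$
We use two classical formulas. First (\cite{ataec}, Exercise~6.4), if
$mP\ne O$ then
$$
\Lambda_t(mP)=m^2\Lambda_t(P)-\log|W_m(t)|. \leqno(3.1)
$$
Second (see for instance \cite{dm}, \S3.1),
$\Lambda_t(Q)=\frac12\lim_j4^{-j}\log\|\varphi_t^{\circ j}(x(Q),1)\|$, where
$\|\cdot\|$ is the maximum norm and
$$
\varphi_t(X,Z)=(X^4-2tX^2Z^2-2XZ^3+t^2Z^4,\ 4X^3Z+4tXZ^3+Z^4)
$$
is the duplication map. The two quartic forms have resultant $\pm\Delta^2$, so
$\log\|\varphi_t(X,Z)\|=4\log\|(X,Z)\|+O(L(t))$. Summing a geometric series, we
find
$$
\Lambda_t(Q)=\tfrac12\log^+|x(Q)|+O(L(t)). \leqno(3.2)
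$$
Together, (2.3), (3.1) and (3.2) give, \textbf{uniformly in the odd integer
$m\ge1$},
$$
\log\max\big(|W_m|^2,\,|W_{m-1}W_{m+1}|\big)=\frac{m^2}6\,g+O(L)
\quad\text{on }\C\setminus\Sigma. \leqno(3.3)
$$
At the zeros of $W_m$ this holds by continuity.

The variation of $\lambda_t(P)$ with $t$ was studied in general by Silverman
\cite{var} and by DeMarco and Mavraki \cite{dm}. Here is what we need.

\begin{stmt}{Lemma 3}
On $\C\setminus\Sigma$ we have $g(t)=3\log^+|t|+O(1)$. The function $g$ is
smooth there, and its second derivatives are $O(\rho(t)^{-2})$.
\end{stmt}

\textit{Proof.} Near any $t_0\in\C$ there are holomorphic functions $q(t)$ and
$z(t)$, with $|q|<1$ and $z\ne0$, such that
$(E_t,P)\simeq(\C^*/q^{\Z},z)$ for $t\notin\Sigma$. If $t_0\notin\Sigma$, this
is the holomorphic variation of the periods and of the elliptic logarithm. If
$t_0\in\Sigma$, the fibre is nodal and $1/j(E_t)=\Delta/(-48t)^3$ has a simple
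zero. Near $t_0$ the family is then isomorphic to a Tate curve whose parameter
$q$ has a simple zero. Since $P$ is a nonsingular point of $E_{t_0}$ other than
$O$, its parameter $z$ is holomorphic at $t_0$, and $z(t_0)\ne0,1$.

In both cases the product formula for $\lambda_t$ (\cite{ataec},
Theorem~VI.3.4) reads
$$
g=\frac{6(\log|z|)^2}{\log|1/q|}+6\log|z|+\log\Big|\frac\Delta q\Big|
-12\log\Big|(1-z)\prod_{j\ge1}(1-q^jz)(1-q^j/z)\Big|.
$$
The last three terms are harmonic on a full neighbourhood of $t_0$. In the
first, the numerator is smooth. The denominator is bounded away from $0$, and
its first and second derivatives are $O(\rho^{-1})$ and $O(\rho^{-2})$. This
proves the lemma on bounded sets.

For large $t$, put $t=s^{-4}$, $x=s^{-2}X$, $y=s^{-3}Y$. The curve becomes
$Y^2+s^3Y=X^3+X$, which has discriminant $s^{12}\Delta$ and is smooth at $s=0$.
Hence $g(t)-3\log|t|$ is a smooth function of $s$ near $0$, and the lemma
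follows.

\medskip

We shall say that $F\in\Z[u]$ has \textit{weight} $N$ if
$$
\log|F(t^3)|\le N\,g(t)+O(L(t))\qquad(t\notin\Sigma). \leqno(3.4)
$$
This is a property of a family of pairs $(F,N)$: the implied constant must be
the same for all of them. Weights add in a product of boundedly many factors,
and a sum of two polynomials of weight $N$ has weight $N$. A fixed polynomial
has weight $0$. Since $g=O(L)$, a weight may be changed by a bounded amount. By
(3.3), for $m$ prime to $6$,
$$
w_m\ \text{has weight}\ \deg w_m=(m^2-1)/12. \leqno(3.5)
$$

Let $\alpha\ne0$ be an algebraic integer. Write $\langle\,\cdot\,\rangle$ for
the mean over all $t\in\C$ such that $t^3$ is a conjugate of $\alpha$, and put
$$
\eta=\eta(\alpha)=\langle g\rangle.
$$
(Up to a constant factor this is the canonical height of $P$ on $E_t$.) By
Lemma~1(c), the mean of the left side of (3.3) is a mean of heights, so it is
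nonnegative. It vanishes if $w_l(\alpha)=0$ for some divisor $l$ of $m$.
Letting $m\to\infty$, we get
$$
\eta\ge0,\qquad\text{and }\ \eta=0\ \text{ if }w_l(\alpha)=0
\text{ for some $l$ prime to }6. \leqno(3.6)
$$
Lemma~3 gives $h(\alpha)=\eta+O(1)$. Since $64\alpha+27$ is a nonzero algebraic
integer,
$\langle\log^+|1/\Delta|\rangle\le\langle\log^+|\Delta|\rangle\le
h(\alpha)+O(1)$. Therefore
$$
h(\alpha)=O(1+\eta),\qquad\langle L\rangle=O(1+\eta). \leqno(3.7)
$$

\begin{stmt}{Proposition 1}
Let $F$ have weight $N\ge1$ and let $\alpha\ne0$ be an algebraic integer. Then
$$
\langle\log|F(t^3)|\rangle\le N\eta+O(1+\eta). \leqno(3.8)
$$
If $F(\alpha)=0$, then
$$
\langle\log|F'(t^3)|\rangle\le\tfrac12\log N+N\eta+O(1+\eta). \leqno(3.9)
$$
\end{stmt}

\textit{Proof.} The first inequality follows from (3.4) and (3.7). For the
second, let $\tau^3$ be a conjugate of $\alpha$, and consider the disc
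$$
|t-\tau|\le\frac{\rho(\tau)}{2\sqrt N}.
$$
On this disc $\rho(t)\ge\rho(\tau)/2$ and $L(t)=O(L(\tau))$. By Lemma~3 and
Taylor's formula there is $\mu\in\C$ such that, on the disc,
$$
g(t)=g(\tau)+\operatorname{Re}\big(\mu(t-\tau)\big)+O(1/N).
$$
So the holomorphic function $F(t^3)\exp(-N\mu(t-\tau))$ is bounded there by
$\exp(Ng(\tau)+O(L(\tau)))$. As $F(\tau^3)=0$, its derivative at $\tau$ is
$3\tau^2F'(\tau^3)$. Cauchy's inequality gives
$$
\log|3\tau^2F'(\tau^3)|\le\tfrac12\log N+Ng(\tau)+O(L(\tau)).
$$
Now take the mean over $\tau$. The mean of $\log|3\tau^2|$ is nonnegative,
since $\tau$ is a nonzero algebraic integer, and (3.9) follows.

\section{Upper bound for $c_n$}

By (3.5), (3.6) and (3.9), the polynomials $\pm w_m$ already have root
discriminant $O(m)$ in degree $(m^2-1)/12$. We must now reach every degree and
control the Galois group, while keeping $\eta=O(1/n)$. Let $n$ be large.

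Choose a power $M$ of $3$ such that $D=(M^2-1)/2$ satisfies
$n/2000<D\le n/200$. This is possible because consecutive values of $D$ have
ratio at most $10$. Define $A,B\in\Z[u]$ by
$$
A(t^3)=W_M^6,\qquad B(t^3)=(W_{M-1}W_{M+1})^3.
$$
By Lemmas 1 and 2, $A$ is monic of degree $D$, $A\equiv u^D\pmod3$,
$\deg B<D$ and $B(0)=\pm1$. Moreover $A$ and $B$ take coprime values at every
algebraic integer. By (3.3),
$$
\log\max(|A(t^3)|,|B(t^3)|)=D\,g+O(L). \leqno(4.1)
$$

Let $k$ be the least integer with $kD>2n/15$. Then $k\le267$ and
$kD\le83n/600$. As $D$ is even, we can choose $r\in\{1,3\}$ so that
$$
n_1=kD+r,\qquad n_2=6n_1+1
$$
are prime to $6$. They are also prime to each other, and for large $n$
$$
\frac{n_1}n>\frac2{15},\qquad\frac45<\frac{n_2}n<\frac56. \leqno(4.2)
$$
Let $\varepsilon\in\{0,1\}$ have the parity of $n$, and put
$d=n-n_1-n_2-2-\varepsilon$. Then $d$ is even and $n/40\le d\le n$.

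By a theorem of Hua \cite{hua}, every large $N\equiv5\pmod{24}$ has
$\gg N^{3/2}(\log N)^{-5}$ representations as a sum of five squares of primes.
Only $N^{1+o(1)}$ of them repeat a prime, or use a prime given in advance.
Apply this twice to $N=12d+5$, avoiding the $O(\log n)$ prime factors of
$6(M^2-1)$. We obtain ten distinct primes $p_1,\dots,p_{10}$, none dividing
$6(M^2-1)$, such that
$$
R=\pm w_{p_1}\cdots w_{p_5},\qquad S=\pm w_{p_6}\cdots w_{p_{10}}
$$
are both monic of degree $d$. Put
$$
U_1=u^rA^k+3B^k,\qquad U_2=u^{6r+1}A^{6k}+3B^{6k},\qquad
T=(u^2+3)(u+3)^\varepsilon.
$$
The polynomials $U_1$ and $U_2$ are monic of degrees $n_1$ and $n_2$, and
Eisenstein at $3$. Our polynomial is
$$
f=U_1U_2\,T\,R+3^e\,B^{7k}S, \leqno(4.3)
$$
where $e\ge5$ is an absolute constant, to be fixed below. It is monic of degree
$n$, and $f(0)$ is a nonzero multiple of $3$.

The two terms of (4.3) have no common root. Indeed a root of $U_1U_2T$ has
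positive $3$-adic valuation, while $BS$ has constant term $\pm1$. At a root of
$R$, the order of $P$ is one of $p_1,\dots,p_5$, and divides none of
$M-1,M+1,p_6,\dots,p_{10}$. Hence neither term vanishes at a root $\alpha$ of
$f$, and we may write
$$
\xi\,\zeta=-3^e,\qquad
\xi=\frac{U_2}{B^{6k}}(\alpha),\qquad
\zeta=\frac{U_1TR}{B^kS}(\alpha). \leqno(4.4)
$$

\begin{stmt}{Lemma 4}
There are constants $n_0$ and $C_0$, independent of $e$, such that for
$n\ge n_0$ every root $\alpha$ of $f$ satisfies
$$
n\,\eta(\alpha)\le2e\log3+C_0,\qquad h(\zeta)\le\tfrac12e\log3+C_0.
$$
\end{stmt}

\textit{Proof.} By (4.1), (3.7) and coprimality,
$h(A(\alpha)/B(\alpha))=D\eta+O(1+\eta)$. Now
$\xi=\alpha^{6r+1}(A(\alpha)/B(\alpha))^{6k}+3$, and $k$ is bounded, so
$$
h(\xi)=n_2\,\eta+O(1+\eta).
$$
Both $U_1TR$ and $B^kS$ have weight $kD+d=n-n_2+O(1)$, so
$$
h(\zeta)\le(n-n_2)\,\eta+O(1+\eta).
$$
By (4.4), $h(\xi)\le e\log3+h(\zeta)$. With (4.2) this gives
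$\frac35n\eta\le e\log3+O(1+\eta)$. For large $n$ the terms $O(\eta)$ can be
absorbed. We get $\frac12n\eta\le e\log3+O(1)$, and then
$h(\zeta)\le\frac14n\eta+O(1)\le\frac12e\log3+O(1)$.

\medskip

We now fix $e\ge5$, once and for all, so that
$$
(e-1)\log3>\tfrac12e\log3+C_0. \leqno(4.5)
$$

Let $v$ be the valuation on $\overline{\Q}_3$ with $v(3)=1$. The constant term
of $U_1U_2TR$ has valuation $3+\varepsilon<e$, so $f$ has the same Newton
polygon as $U_1U_2TR$. Thus $f$ has
$$
n_2,\ \ n_1,\ \ 2,\ \ \varepsilon,\ \ d\quad\text{roots of valuation}\quad
\frac1{n_2},\ \ \frac1{n_1},\ \ \frac12,\ \ 1,\ \ 0 \leqno(4.6)
$$
respectively. Each of the first three packets is the set of roots of an
Eisenstein polynomial over $\Q_3$.

\begin{stmt}{Lemma 5}
For $n\ge n_0$ the polynomial $f$ is irreducible, with Galois group $S_n$.
\end{stmt}

\textit{Proof.} The $n_2$ roots of the first packet belong to a single
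irreducible factor of $f$. Suppose there is another factor, and let $\alpha$ be
one of its roots. Under every embedding of $\Q(\alpha)$ in $\overline{\Q}_3$ we
have $v(\alpha)\ne1/n_2$. Since $U_2$ is Eisenstein,
$$
v(\xi)\le v(U_2(\alpha))=\min(n_2v(\alpha),1)\le1.
$$
By (4.4), $v(\zeta)\ge e-1$ under every such embedding. So
$h(\zeta)=h(1/\zeta)\ge(e-1)\log3$, which contradicts Lemma~4 and (4.5).
Therefore $f$ is irreducible.

We have $f\equiv u^{n-d}R\pmod3$, and $R$ is separable modulo $3$ by Lemma~2.
So the $d$ roots of valuation $0$ are unramified over $\Q_3$. The root of
valuation $1$, if there is one, lies in $\Q_3$. The numbers $n_2$, $n_1$, $2$
are prime to $3$, so the inertia group is tame, hence cyclic. A generator is a
product of three disjoint cycles of lengths $n_2$, $n_1$ and $2$. These lengths
are pairwise coprime, so each of the three cycles belongs to the Galois group.

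Suppose the group preserves a partition into blocks of size $b$, with $1<b<n$.
The support of a cycle in the group either lies in one block or is a union of
blocks. As $n_2>n/2$, we must have $b\mid n_2$. Then $b\nmid n_1$, so
$b\ge n_1$, and $n/b\le7$ by (4.2). Thus $n_2/n$ is a fraction with denominator
at most $7$. No such fraction lies strictly between $\frac45$ and $\frac56$.
The group is therefore primitive. It contains a transposition, so it is $S_n$.

\medskip

It remains to bound the discriminant. Since $e$ is fixed, both terms of (4.3)
have weight $7kD+d=n+O(1)$. So $f$ has weight $n$. As $f$ is irreducible, (3.9)
and Lemma~4 give
$$
\log\rd(f)=\langle\log|f'(t^3)|\rangle
\le\tfrac12\log n+n\eta+O(1+\eta)\le\tfrac12\log n+O(1).
$$
The finitely many degrees $n<n_0$ only affect the constant. We have proved the
following, to be compared with (1.1) and (1.2).

\begin{stmt}{Theorem 1}
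There is an absolute constant $C$ such that, for every $n\ge1$, some monic
irreducible $f\in\Z[u]$ of degree $n$ has Galois group $S_n$ and
$$
|\disc f|\le(Cn)^{n/2}.
$$
Thus $b_n\le c_n=O(\sqrt n)$.
\end{stmt}

\section{Upper bound for $a_n$}

The reason for Simon's bound (1.3) is that distinct cyclotomic polynomials have
very small resultants, so that many of them can be multiplied together at
little cost. We apply the same idea to the factors of the $w_m$.

For $m>1$ prime to $6$, let $\Psi_m\in\Z[u]$ be the monic factor of $w_m$ whose
roots are the $u=t^3$ for which $P$ has order exactly $m$ on $E_t$. By Lemma~2,
$w_m$ is separable, so $w_m=\pm\prod_{1<l\mid m}\Psi_l$. M\"obius inversion
gives
$$
\deg\Psi_m=\frac{m^2}{12}\prod_{p\mid m}(1-p^{-2})\ge\frac{m^2}{20}.
\leqno(5.1)
$$
If $\alpha$ is a root of $\Psi_m$, then $\eta(\alpha)=0$, and $\Psi_m'(\alpha)$
divides the nonzero algebraic integer $w_m'(\alpha)$. Applying (3.9) to $w_m$,
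for each Galois orbit of roots, we get
$$
\rd(\Psi_m)=O(m). \leqno(5.2)
$$

\begin{stmt}{Lemma 6}
If $m$ and $m'$ are prime to $6$ and $m<m'<2m$, then
$\Res(\Psi_m,\Psi_{m'})=\pm1$.
\end{stmt}

Otherwise a root of $\Psi_m$ and a root of $\Psi_{m'}$ would be congruent
modulo a prime ideal above some prime $p$. We can choose cube roots $t$ and
$t'$ of them which are also congruent. Then $E_t$ and $E_{t'}$ have the same
reduction, on which $P$ is a nonsingular point. For an integral Weierstrass
equation, reduction is a homomorphism on the points with nonsingular reduction,
and the torsion of its kernel is $p$-primary (\cite{aec}, VII.2 and IV.3). So
the order of the reduced point is $m$ divided by a power of $p$, and also $m'$
divided by a power of $p$. This is impossible, as $1<m'/m<2$.

\medskip

Let $n$ be large and $J=4n^{1/3}$. There are $J/3+O(1)$ integers $m$ prime to
$6$ with $J<m\le2J$. By (5.1), the degrees of the corresponding $\Psi_m$ add up
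to more than $n$. Multiply these polynomials together one at a time, and stop
just before the degree exceeds $n-n_0$. The product $\Pi$ has degree $n-\nu$,
where $n_0\le\nu\le n_0+J^2$. By Lemma~6 and (5.2), $\Pi$ is separable and
$\rd(\Pi)=O(J)$.

Let $f$ be the polynomial (4.3) of degree $\nu$, so that
$\rd(f)=O(\sqrt\nu)=O(J)$. The roots of $\Pi$ are units, by Lemma~1(b), whereas
$f$ is irreducible and $3\mid f(0)$. So $f$ and $\Pi$ are coprime. Since $f$
has weight $\nu$ and $\eta$ vanishes at the roots of $\Pi$, (3.8) gives
$\log|\Res(f,\Pi)|=O(n)$. Finally
$$
\disc(f\Pi)=\disc f\cdot\disc\Pi\cdot\Res(f,\Pi)^2,
$$
so $f\Pi$ has degree $n$ and $0<\rd(f\Pi)=O(J)$. This improves (1.3):

\begin{stmt}{Theorem 2}
There is an absolute constant $C$ such that, for every $n\ge1$, some monic
$F\in\Z[u]$ of degree $n$ satisfies
$$
0<|\disc F|\le(Cn)^{n/3}.
$$
Thus $a_n=O(n^{1/3})$.
\end{stmt}

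One might hope to make this last polynomial irreducible by a perturbation like
(4.3), and so lower the exponent in Theorem~1. There is an obstacle.

\begin{stmt}{Proposition 2}
Let $F,V\in\Z[u]$ have no common root, with $F$ monic of degree $n>\deg V$.
Suppose that the absolute values of all their coefficients add up to at most
$H^n$. Then there is $c\in\C$, with $|c|\le1$, such that
$$
\rd(F+cV)\ge\frac{\sqrt n}{2H^2}.
$$
\end{stmt}

Indeed, the roots $\alpha$ of $F+cV$ are the solutions of $\phi(\alpha)=c$,
where $\phi=-F/V$. The integral of $(1+|u|^2)^{-2}$ over $\C$ is $\pi$, which
is also the area of the unit disc. By the change of variables $c=\phi(u)$, some
$c$ in this disc satisfies
$$
\sum_\alpha|\phi'(\alpha)|^{-2}(1+|\alpha|^2)^{-2}\le1.
$$
The inequality of the means then gives
$\prod_\alpha|\phi'(\alpha)|(1+|\alpha|^2)\ge n^{n/2}$. Now
$|(F+cV)'(\alpha)|=|V(\alpha)\phi'(\alpha)|$ and
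$\prod_\alpha|V(\alpha)|=|\Res(F,V)|\ge1$. Also
$\prod_\alpha(1+|\alpha|^2)\le2^nH^{2n}$, because the Mahler measure of $F+cV$
is at most $H^n$. The proposition follows.

\medskip

So, for bounded $H$, no estimate valid for all $|c|\le1$ can go below the order
$\sqrt n$. This is not a lower bound for $b_n$. We do not know whether the
exponents $\frac12$ and $\frac13$ are optimal, nor even whether $a_n$, $b_n$
and $c_n$ tend to infinity.

\end{document}
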